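\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{kam}{Classical KAM theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\sh}{\mathsf h}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\nobreak\smallskip\noindent\ignorespaces}
\newcommand{\step}[1]{\bigskip\noindent{\sl #1}\par\nobreak\smallskip\noindent\ignorespaces}

\title{On the measure of invariant tori in mechanical systems:\\
a short proof for all analytic potentials}
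\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $H=\frac12|y|^2+\e f(x)$ on $\R^n\times\T^n$, with $f$ real--analytic. Biasco and Chierchia showed that, for generic $f$ and small $\e$, Lagrangian invariant tori fill any bounded region up to measure $\e|\ln\e|^a$. We give a short proof, which needs no analysis of the singularities of action--angle variables and no twist in the resonant degree of freedom. It applies to every real--analytic $f$ and gives $a=2n+9$.
\end{abstract}

\section{Introduction and results}

By Kolmogorov's theorem \cite{K}, most invariant tori of a non--degenerate integrable system survive a small perturbation. For the mechanical system
\begin{equation}\label{H}
H(y,x)=\tfrac12|y|^2+\e f(x),\qquad (y,x)\in\R^n\times\T^n,\quad \T=\R/2\pi\Z,
\end{equation}
the surviving, or primary, tori leave out of a bounded region a set of measure $O(\sqrt\e)$ \cite{Nei,P82}. The pendulum shows that this cannot be improved. It also shows what is being overlooked, since the inside of its separatrix is filled with invariant curves of another homotopy type. Tori of this secondary kind are created near simple resonances. Arnold, Kozlov and Neishtadt conjectured that, once they are counted, what remains has in general measure of order $\e$, the size of the double resonances \cite[Remark 6.18]{AKN}.

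In 2015 Biasco and Chierchia \cite{BC15} announced the bound $\e|\ln\e|^a$ for a generic class $\cP_s$ of analytic potentials, and outlined a proof. Their complete proof \cite{BC}, for a slightly different generic class and with $a=11n+4$, builds on the three papers \cite{BC20,BC23,BC24}. It follows the action--angle variables of the averaged systems up to an exponentially small distance from the separatrices, and its core is an estimate of the set where the twist is small.

{\sl We show that neither of these two analyses is needed for the bound $\e|\ln\e|^a$, and that the bound holds without any genericity assumption.}

\head{Functional setting}
Let $n\ge2$ and $s>0$.\footnote{For $n=1$ almost every orbit is a closed curve, and part (a) below is trivial.} We write $|\cdot|$ for the Euclidean norm and $|k|_1=\sum|k_j|$. A {\sl KAM torus} is a real--analytic, Lagrangian, invariant $n$--torus on which the flow is conjugate to a linear flow with Diophantine frequency.

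Let $\cB^n_s$ be the Banach space of real functions on $\T^n$ with zero average and finite norm $\sup_k|f_k|e^{|k|_1s}$. Let $\Z^n_\sharp$ be the set of non--zero integer vectors whose first non--zero entry is positive, and $\Z^n_*$ the set of its primitive elements. The numbers $z_k=f_ke^{|k|_1s}$, $k\in\Z^n_\sharp$, are coordinates on $\cB^n_s$. Taking them independent and uniformly distributed in the unit disc defines a probability measure $\mu_s$ on the closed unit ball.

\head{The class $\cP_s$ of Biasco and Chierchia}
For $k\in\Z^n_*$ put $F_k(q)=\sum_{j\ne0}f_{jk}e^{\ii jq}$. Put also $K_s(\delta)=\frac2s\ln\frac{c_*}\delta$, where $c_*>1$ is a fixed constant. A function in the closed unit ball of $\cB^n_s$ belongs to $\cP_s$ if, for some $\delta>0$ and all $k\in\Z^n_*$,
\begin{itemize}
\item[(P1)] $|z_k|\ge\delta|k|_1^{-(n+3)/2}$ when $|k|_1>K_s(\delta)$;
\item[(P2)] $|F_k'|+|F_k''|>0$ on $\R$ when $|k|_1\le K_s(\delta)$;
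\item[(P3)] $3F_k''F_k''''\ne5(F_k''')^2$ at the minima of $F_k$ when $|k|_1\le K_s(\delta)$.
\end{itemize}

\begin{thm}
{\bf (a)} Let $B\subset\R^n$ be bounded. There is $\e_0=\e_0(n,s,B)>0$ such that, for every $f$ in the closed unit ball of $\cB^n_s$ and every $0<\e<\e_0$, the points of $B\times\T^n$ that lie on no KAM torus of \eqref{H} form a set of outer measure at most $\e|\ln\e|^{2n+9}$. In particular this holds for $f\in\cP_s$.

\noindent
{\bf (b)} The class $\cP_s$ has full $\mu_s$--measure, contains an open dense subset of the unit ball, and is prevalent.\footnote{A set is prevalent if it contains a Borel set all of whose translates have full measure for one compactly supported probability measure. No bounded set has this property, so the last assertion refers to the set defined by (P1)--(P3) in the whole of $\cB^n_s$.}
\end{thm}

\head{Comments and remarks}
\begin{itemize}
\item[(i)] After subtracting a constant and rescaling $\e$, every real--analytic potential lies in the unit ball of some $\cB^n_s$. Thus (a) answers the question, raised in \cite[Remark (vi)]{BC15}, whether the estimate holds for all potentials. Part (b) is included only to recover the whole statement of \cite{BC15}.

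\item[(ii)] The first simplification is to stay away from the separatrices. Measure actions in units of $\sqrt\e$, and ignore logarithms. Near a simple resonance, at distance $r$ from the other resonances, the averaged Hamiltonian is
$$\tfrac12|\hat y|^2+\tfrac12p^2+V(q)+O(r^{-2}),$$
where $V$ is an explicit trigonometric polynomial. We discard a layer of width $1/r$ in $p$ around the critical levels of $\frac12p^2+V$. This is affordable because $\int dr/r$ diverges only logarithmically. Outside the layer, Koebe's theorem gives all the estimates we need, however degenerate $V$ may be.

\item[(iii)] The second simplification is to vary only the fast actions $\hat y$. The ratios of the fast frequencies to the slow one depend on $\hat y$ in a non--degenerate way, even where the slow oscillator has no twist. It follows that one of the Hamiltonians $H$ and $e^H$ satisfies Kolmogorov's condition.

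\item[(iv)] For generic potentials, \cite{BC} proves more than the bound $\e|\ln\e|^a$: away from double resonances the non--torus set is exponentially small. Our method does not give this, and it does not remove the logarithms. An extension of \cite{BC} to convex unperturbed Hamiltonians is outlined in \cite{BBCZ}. Secondary tori near one fixed resonance were studied by Medvedev, Neishtadt and Treschev \cite{MNT}.

\item[(v)] The general plan (resonant zones, averaging, KAM theory for the averaged system) and the idea of the proof of (b) come from \cite{BC15}. Lemma~\ref{av} is the usual resonant normal form \cite{P93}, proved again because we need it on a complex domain. The non--degeneracy condition in Step 5 is Bruno's, a special case of R\"ussmann's; see \cite{Roy} for these conditions. Replacing a Hamiltonian by a function of itself is an old device, going back to Poincar\'e. Apart from textbook facts, the only result we quote is the classical KAM theorem for primary tori.
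\end{itemize}

\section{Proof of the Theorem}

We start with {\bf part (a)}. Let $B\subset\{|y|\le R_B\}$. Dividing $y$ by $\sqrt\e$ and rescaling time, we may take
$$H=\tfrac12|y|^2+f(x),\qquad |y|\le R:=R_B/\sqrt\e .$$
Set $K:=\ln R\cdot\ln\ln R$. The letters $C,c$ denote positive constants that depend only on $n$ and $s$, and $R$ is large in terms of $n$ and $s$. We shall prove that the non--torus set has outer measure at most
\begin{equation}\label{goal}
CK^{2n+8}R^{n-2}.
\end{equation}
Multiplying by $\e^{n/2}$ then gives (a).

A quantity is {\sl negligible} if it is at most $e^{-cK}$. A number or matrix is {\sl tame} if its norm is at most $R^C$. Since $K/\ln R\to\infty$, a tame multiple of a negligible quantity is negligible. A real--analytic map is {\sl tame} on a real set if it extends holomorphically to the complex $R^{-C}$--neighbourhood of that set and is bounded there by $R^C$; for angles we use lifts over one period. By Cauchy's estimates and the contraction principle, tameness is preserved, with a larger $C$, by differentiation, by composition, and by the implicit and inverse function theorems when the relevant Jacobian matrix has a tame inverse.

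We say that a Hamiltonian has {\sl property $(*)$ at a point $w$} if
\begin{itemize}
\item[$(*)$] the ball of centre $w$ and radius $R^{-C}$ is covered by KAM tori, up to a set of negligible outer measure.
\end{itemize}
A real--analytic symplectic embedding that is tame at $w$ carries $(*)$ to the image of $w$. Indeed it preserves volume, so its differential has a tame inverse and the image of the ball contains a ball of radius $R^{-C}$.

The following is \cite[Theorem 1]{BC18}, for Diophantine exponent $n$ and an action domain reduced to a point. It is the theorem of \cite{P01} with the dependence on the data made explicit.

\begin{kam}
There is $c_0=c_0(n)>0$ with the following property. Let $\sh(I)+P(I,\varphi)$ be real--analytic, with $\sh$ and $P$ holomorphic for $|I-I_*|_\infty<\rho$, $|{\rm Im}\,\varphi|_\infty<\varsigma\le1$. With suprema over this domain, put
$$M=\sup\|\sh''\|,\qquad \mu=|\det\sh''(I_*)|/M^n,\qquad \eta=\sup|P|/(M\rho^2).$$
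If $\mu>0$ and $\eta\le c_0\mu^8\varsigma^{4n+4}$, then the real points with $|I-I_*|_\infty<c_0\mu^2\rho$ lie on KAM tori, except for a set of outer measure at most $c_0^{-1}\rho^n\mu^{-3}\varsigma^{-3n-3}\sqrt\eta$.
\end{kam}

\noindent
We use only this consequence:
\begin{itemize}
\item[(KAM)] If $\sh$ is tame at $I_*$, $|\det\sh''(I_*)|\ge R^{-C}$, and $P$ is negligible on the complex $R^{-C}$--neighbourhood of $\{I_*\}\times\T^n$, then $\sh+P$ has property $(*)$ at every point of $\{I_*\}\times\T^n$.
\end{itemize}

Step 1 defines a set of good points, whose complement obeys \eqref{goal}. Steps 2--5 prove $(*)$ at every good point.

\step{Step 1. Resonances and good points}
For $k\in\Z^n_*$ with $|k|_1\le K$, write
$$y=p\,\frac k{|k|}+\hat y,\qquad \hat y\in k^\perp,\qquad q=k\cdot x,$$
and define
$$r_k(\hat y):=\frac1{8K}\min_{\ell\in\Z^n\setminus\Z k,\ |\ell|_1\le K}|\ell\cdot\hat y|,
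\qquad V_k(q):=\sum_{|jk|_1\le K}f_{jk}e^{\ii jq}.$$
Note that $r_k(\hat y)\le|\hat y|$. Let $\cC_k$ be the set of values of $V_k$ at its {\sl complex} critical points. It has at most $2K$ elements, and equals $\{0\}$ if $V_k\equiv0$.

A point $(y,x)$ with $|y|\le R$ is {\sl non--resonant} if $|k\cdot y|\ge4K^3$ for all these $k$. It is {\sl $k$--good} if $|k\cdot y|<4K^3$, $r:=r_k(\hat y)\ge K^4$, and
\begin{equation}\label{good}
|p-\zeta|\ge2K/r\quad\text{for all $\zeta\in\C$ such that }\tfrac12\zeta^2+V_k(q)\in\cC_k .
\end{equation}
It is {\sl good} if it is non--resonant, or $k$--good for some $k$.

\begin{lemma}\label{meas}
The points with $|y|\le R$ that are not good have measure at most $CK^{2n+8}R^{n-2}$.
\end{lemma}

\begin{proof}
For such a point, choose $k$ with $|k\cdot y|<4K^3$ and $\ell$ attaining the minimum in $r_k(\hat y)$. There are at most $CK^{2n}$ pairs $(k,\ell)$; fix one. The projection $\hat\ell$ of $\ell$ on $k^\perp$ satisfies $|\hat\ell|\ge1/|k|$, because $|k|^2|\hat\ell|^2=|k|^2|\ell|^2-(k\cdot\ell)^2$ is a positive integer.

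If $r<K^4$, then $|p|<4K^3/|k|$ and $|\hat\ell\cdot\hat y|<8K^5$. These points have measure at most $CK^8R^{n-2}$.

Otherwise \eqref{good} fails. For given $x$ and $\hat y$ there are at most $4K$ numbers $\zeta$, so $p$ lies in a set of length at most $16K^2/r=128K^3/|\hat\ell\cdot\hat y|$. These points have measure at most
$$CK^3\int_{|\hat y|\le R,\ |\hat\ell\cdot\hat y|\ge1}\frac{d\hat y}{|\hat\ell\cdot\hat y|}
\le CK^3|k|R^{n-2}\ln(KR)\le CK^5R^{n-2}.\qedhere$$
\end{proof}

\step{Step 2. Averaging}
Let $\sigma=s/4$. For $D\subset\C^n$ let $D_\rho$ be its open $\rho$--neighbourhood, and let $\T^n_\varsigma$ be the complex strip $|{\rm Im}\,x|_\infty<\varsigma$. We use the norms
$$\|u\|_{\rho,\varsigma}=\sum_{\ell\in\Z^n}e^{|\ell|_1\varsigma}\sup_{y\in D_\rho}|u_\ell(y)|.$$
They are submultiplicative and dominate the supremum on $D_\rho\times\T^n_\varsigma$.

\begin{lemma}\label{av}
Let $\Lambda$ be $\{0\}$ or $\Z k$, let $K^2\le r\le R$, and let $D\subset\C^n$ be bounded and invariant under conjugation. Assume that
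$$|\ell\cdot y|\ge r\qquad\text{for }y\in D_{3r},\ \ell\notin\Lambda,\ |\ell|_1\le K.$$
Then there is a real--analytic symplectic embedding $\Phi$ of $D_r\times\T^n_\sigma$, which moves $y$ by at most $C/r$ and $x$ by at most $C/r^2$, such that
$$H\circ\Phi=\tfrac12y\cdot y+\sum_{\ell\in\Lambda,\ |\ell|_1\le K}f_\ell e^{\ii\ell\cdot x}+G+P .$$
Here $G$ has Fourier modes only in $\Lambda$, $\|G\|_{r,\sigma}\le C/r^2$, and $\|P\|_{r,\sigma}$ is negligible.
\end{lemma}

\begin{proof}
We describe one step, which passes from $(\rho,\varsigma)$ to $(\rho-\delta r,\varsigma-\delta\sigma)$, with $c/K\le\delta\le1$. Call the two norms $\|\cdot\|$ and $\|\cdot\|'$. Suppose the Hamiltonian is $\frac12y\cdot y+g+P$, where $g$ has modes only in $\Lambda$ and $\|g\|+\|P\|\le\|f\|_{3r,3\sigma}+1\le C$.

Split $P=P^0+P^1+P^2$, where $P^2$ contains the modes with $|\ell|_1>K$, and $P^0$ and $P^1$ contain the remaining modes inside and outside $\Lambda$ respectively. Let $\phi^t$ be the Hamiltonian flow of
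$$\chi=\sum_\ell\frac{P^1_\ell(y)}{\ii\,\ell\cdot y}\,e^{\ii\ell\cdot x},\qquad \|\chi\|\le\frac{\|P\|}r,
\qquad\{\tfrac12y\cdot y,\chi\}=-P^1 .$$
Recall that $\delta r\ge cK$ is large. By Cauchy's estimates, for $0\le t\le1$ the map $\phi^t$ sends the smaller domain into the larger one, moving $y$ by at most $C\|P\|/(\delta r)$ and $x$ by at most $C\|P\|/(\delta r^2)$. Dividing the loss of domain into $j$ parts, the $j$--fold bracket of a function $u$ with $\chi$ has $\|\cdot\|'$--norm at most $(Cj\|P\|(\delta r)^{-2})^j\|u\|$. Summing the Lie series,
$$\|u\circ\phi^t-u\|'\le C(\delta r)^{-2}\|P\|\,\|u\|.$$
The new Hamiltonian is $\frac12y\cdot y+(g+P^0)+P_+$, where
$$P_+=P^2+\int_0^1(P^1-P^1\circ\phi^t)\,dt+(g+P)\circ\phi^1-(g+P).$$
Therefore $\|P_+\|'\le\big(e^{-K\delta\sigma}+C(\delta r)^{-2}\big)\|P\|$.

Start from $(3r,3\sigma)$ with $g=0$, $P=f$ and $\delta=1$. Since $e^{-K\sigma}\le R^{-2}\le r^{-2}$, this step leaves a remainder of norm at most $C/r^2$. Then make $m=\lfloor K\sigma/2\rfloor$ steps with $\delta=1/m$. Each of them at least halves the remainder, because $e^{-2}+CK^{-2}\le\frac12$. The terms $P^0$ of these $m$ steps add up to $G$, and the bounds on $G$ and $\Phi$ follow by summing geometric series. The last remainder is at most $2^{-m}$.
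\end{proof}

Let $w_0=(y_0,x_0)$ be a good point. In both cases below, $y_0$ is within distance $r/4$ of $D$. Since $\Phi$ is close to the identity, Brouwer's theorem gives a real point $w_*$ with $\Phi(w_*)=w_0$, and $\Phi$ is tame there. So it suffices to prove $(*)$ for $H\circ\Phi$ at $w_*$.

If $w_0$ is non--resonant, apply Lemma~\ref{av} with $\Lambda=\{0\}$, $D=\{y_0\}$ and $r=K^2$. The integrable part $\frac12y\cdot y+G(y)$ has Hessian close to the identity, and (KAM) gives $(*)$.

From now on $w_0$ is $k$--good, with coordinates $p_0,q_0,\hat y_0$. Put $r=r_k(\hat y_0)$, $V=V_k$ and $\cC=\cC_k$. Apply Lemma~\ref{av} with $\Lambda=\Z k$ and the complex {\sl radial} disc
$$D=\{(1+\lambda)\hat y_0:\ \lambda\in\C,\ |\lambda|\le\tfrac12\}.$$
On $D_{3r}$ the divisors are at least $4Kr-3Kr\ge r$, as required. We obtain $H\circ\Phi=\cH+P$, where
$$\cH=\tfrac12|\hat y|^2+h(p,q,\hat y),\qquad h=\tfrac12p^2+V(q)+G(p,q,\hat y).$$

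The shape of $D$ is recorded by the following norm on $k^\perp$:
$$N(v):=\min_{\lambda\in\R}\big(|\lambda|+|v-\lambda\hat y_0|/r\big),\qquad
N(\hat y_0)\le1,\qquad \frac{|v|}R\le N(v)\le\frac{|v|}r .$$
Consider real points with $|p|\le r/4$ and $|\hat y-\hat y_0|\le r/4$. If $N(v)\le1$, $\zeta\in\C$ and $|\zeta|\le\frac14$, then $y+\zeta v$ is within distance $3r/4$ of $D$. Also, $G$ is holomorphic and bounded by $C/r^2$ for $y\in D_r$ and $|{\rm Im}\,q|<\sigma$. Cauchy's estimates give, at these real points,
\begin{equation}\label{G}
|\partial G|\le C/r^2,\qquad|\partial\,\partial_vG|\le C\,N(v)/r^2 .
\end{equation}
Here $\partial$ is any derivative of order $0$, $1$ or $2$ in $(p,q,\hat y)$, and $\partial_v$ is the derivative with respect to $\hat y$ in the direction $v$.

\step{Step 3. The slow orbit through a good point}
Let $p_*,q_*,\hat y_*$ be the coordinates of $w_*$, and put
$$E_*:=h(p_*,q_*,\hat y_*),\qquad\theta:=K^2/r^2\le1 .$$
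For $E_c\in\cC$, let $\pm\zeta$ be the roots of $\frac12\zeta^2+V(q_0)=E_c$. From \eqref{good} and $|p_*-p_0|\le C/r$ we get
$$|\tfrac12p_*^2+V(q_0)-E_c|=\tfrac12|p_*-\zeta|\,|p_*+\zeta|\ge\tfrac12(2K-C)^2/r^2 .$$
The gradient of $x\mapsto V(k\cdot x)$ is bounded by $\sum|\ell||f_\ell|\le C$, so $|V(q_*)-V(q_0)|\le C/r^2$. Together with \eqref{G} this gives
\begin{equation}\label{gap}
\dist(E_*,\cC)\ge\theta .
\end{equation}

In this step $\hat y=\hat y_*$ is fixed. Let $\gamma$ be the connected component of $\{h=E_*,\ |p|\le r/4\}$ in the $(p,q)$--cylinder that contains $(p_*,q_*)$. Since $|V+G|\le C$, we have $|p|\le5K^3<r/4$ on $\gamma$.

\begin{lemma}\label{koebe}
If $\dist(V(q),\cC)\ge d>0$, then $|V'(q)|\ge d/4\pi$ and $|V''(q)|\le4|V'(q)|^2/d$.
\end{lemma}

\begin{proof}
The hypothesis excludes a constant $V$. Being real on $\R$, $V$ is a Laurent polynomial in $e^{\ii q}$ with poles at both $0$ and $\infty$. It therefore defines a proper map $\C/2\pi\Z\to\C$, which is a covering outside $\cC$. So $V$ has an inverse branch $g$, with values in $\C$, on the disc of centre $V(q)$ and radius $d$, such that $g(V(q))=q$. This branch is univalent.

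At the centre, $g'=1/V'$ and $g''=-V''/V'^3$. Bieberbach's inequality $|g''|\le4|g'|/d$ is the second claim. By Koebe's one--quarter theorem, the image of $g$ contains a disc of radius $d|g'|/4$. The $2\pi$--periodic function $V$ is injective on that disc, so its radius is at most $\pi$. This is the first claim.
\end{proof}

\begin{lemma}\label{X}
In a neighbourhood of $\gamma$ there is a smooth vector field $X$ with $dh(X)=1$, such that $|X|+|\dv X|\le C/\theta$ on $\gamma$.
\end{lemma}

\begin{proof}
Note that $C/r^2=C\theta/K^2$. At points of $\gamma$ with $|p|\le\sqrt\theta$ we thus have $|V(q)-E_*|\le2\theta/3$. By \eqref{gap}, Lemma~\ref{koebe} applies there with $d=\theta/3$, and \eqref{G} gives
$$|h_q|\ge\tfrac12|V'|\ge c\theta,\qquad |h_{qq}|\le12V'^2/\theta+\theta\le Ch_q^2/\theta .$$
At points with $|p|\ge\sqrt\theta/2$ we have $|h_p|\ge\sqrt\theta/4$ and $|h_{pp}|\le2$.

Choose a smooth $\kappa(p)\in[0,1]$, equal to $1$ for $|p|\le\sqrt\theta/2$ and to $0$ for $|p|\ge\sqrt\theta$, with $|\kappa'|\le C/\sqrt\theta$. Set
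$$X=\frac\kappa{h_q}\,\partial_q+\frac{1-\kappa}{h_p}\,\partial_p,\qquad\text{so that}\qquad
\dv X=-\kappa\frac{h_{qq}}{h_q^2}-(1-\kappa)\frac{h_{pp}}{h_p^2}-\frac{\kappa'}{h_p}.$$
Every term is bounded by $C/\theta$.
\end{proof}

In particular $c\theta\le|\nabla h|\le CK^3$ on $\gamma$. Hence $\gamma$ is a periodic orbit of $\dot q=h_p$, $\dot p=-h_q$. We denote the time of this flow by $t$ and the period of $\gamma$ by $T$.

The second derivatives of $h$ are bounded by $C$. So, in a square of side $c\theta$ centred at a point of $\gamma$ and aligned with the tangent, the level set is a graph of bounded slope. At most $CK^3/\theta^2$ such squares cover $\gamma$. The length of $\gamma$ is thus between $c\theta$ and $CK^3/\theta$, and {\sl $T$ and $1/T$ are tame}.

\step{Step 4. Non--degeneracy in the fast actions}
For $(E,\hat y)$ near $(E_*,\hat y_*)$, the orbit $\gamma$ continues to a closed curve $\gamma(E,\hat y)\subset\{h(\cdot,\cdot,\hat y)=E\}$. Define its {\sl drift} by
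$$\Delta(E,\hat y):=\oint_{\gamma(E,\hat y)}W\,dt\ \in k^\perp,\qquad W:=\nabla_{\hat y}\cH=\hat y+\nabla_{\hat y}G .$$

\begin{lemma}\label{drift}
At $(E_*,\hat y_*)$ we have $N(\partial_v\Delta-Tv)\le\frac12T\,N(v)$ for all $v\in k^\perp$. Consequently $\partial_{\hat y}\Delta$ has a tame inverse.
\end{lemma}

\begin{proof}
For any smooth $u(p,q,\hat y)$ we have the Gelfand--Leray formula
$$\partial_v\oint u\,dt=\oint\big(\partial_vu-\dv(u\,\partial_vh\,X)\big)\,dt .$$
To see this, cut $u$ off outside a small neighbourhood of $\gamma$ and write $\oint u\,dt=\iint u\,\delta_0(h-E_*)\,dp\,dq$, with $\delta_0$ the Dirac mass. Then differentiate, use $\delta_0'(h-E_*)=X\cdot\nabla[\delta_0(h-E_*)]$, and integrate by parts.

Apply the formula to the components of $W$. Since $\partial_vh=\partial_vG$,
$$\partial_v\Delta-Tv=\oint\Big(\nabla_{\hat y}\partial_vG-W\dv(\partial_vG\,X)-\partial_vG\;(X\cdot\nabla_{p,q})\nabla_{\hat y}G\Big)\,dt .$$
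We have $N(W)\le2$, because $N(\hat y_0)\le1$ and $|W-\hat y_0|\le C/r$. By \eqref{G}, Lemma~\ref{X} and $N\le|\cdot|$, each of the three terms of the integrand has $N$--norm at most
$$\frac{C\,N(v)}{r^2\theta}=\frac{C\,N(v)}{K^2}.$$
This proves the inequality. It implies $|v|\le R\,N(v)\le(2R/T)\,|\partial_v\Delta|$.
\end{proof}

\step{Step 5. Action--angle variables and conclusion}
Choose $U\in{\rm GL}(n,\Z)$ with first row $k$ and entries at most $K+1$ in modulus.\footnote{Complete $k$ to a linearly independent system with $n-1$ coordinate vectors. The closed parallelepiped spanned by this system contains a basis of $\Z^n$ that begins with the primitive vector $k$.} In the symplectic variables $(J_1,\hat J)=U^{-T}y$, $(q,\hat\xi)=Ux$ we have
$$\hat y=A\hat J,\qquad p=|k|J_1+b\cdot\hat J,$$
where $A:\R^{n-1}\to k^\perp$ is a linear isomorphism, and $U^{\pm1}$, $A^{\pm1}$, $b$ are tame. Now $\cH$ is a function of $z=(J_1,q)$ and $\hat J$ only, and the time of its flow is $t/|k|$. While $z$ goes once around $\gamma(E,\hat y)$, the angles $\hat\xi$ advance by
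\begin{equation}\label{adv}
\frac1{|k|}\oint\partial_{\hat J}\cH\,dt=\frac1{|k|}\Big(A^T\Delta(E,A\hat J)+b\oint dq\Big).
\end{equation}
The last integral is a constant multiple of $2\pi$.

We need the Liouville--Arnold theorem with polynomial bounds.

\begin{lemma}\label{aa}
There is a symplectic embedding $\Psi(I,\varphi)$ of $\{|I-I_*|<R^{-C}\}\times\T^n$, tame on $\{I_*\}\times\T^n$, such that $\hat I=\hat J$, $w_*\in\Psi(\{I_*\}\times\T^n)$ and $\cH\circ\Psi=\sh(I)$. The frequency $\omega=(\omega_1,\hat\omega)=\nabla\sh$ satisfies $\omega_1(I_*)=2\pi|k|/T$, and $2\pi\hat\omega/\omega_1$ equals \eqref{adv}.
\end{lemma}

\begin{proof}
Put $\nu=2\pi|k|/T$ and $\cE_*=\cH(w_*)$, and let $\hat J_*$ be the value of $\hat J$ at $w_*$. Parametrize $\gamma$ as $z_*(\psi)$, $\psi\in\T$, so that $\dot\psi=\nu$ along the flow of $\cH$. Cauchy's local existence theorem, applied at each real $\psi$, shows that $z_*$ is tame.

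Since $|\nabla_z\cH|\ge c\theta$ on $\gamma$, the implicit function theorem gives a tame scalar function $u(\psi,\cE,\hat J)$, vanishing at $(\cE_*,\hat J_*)$, such that
$$Z:=z_*(\psi)+u\,\nabla_z\cH(z_*(\psi),\hat J_*)\qquad\text{satisfies}\qquad\cH(Z,\hat J)=\cE .$$
For $(\cE,\hat J)$ within distance $R^{-C}$ of $(\cE_*,\hat J_*)$, the map $\psi\mapsto Z$ is a regular parametrization of a level curve. By continuity it covers that curve exactly once.

Let $\alpha$ be the pull--back of $J_1\,dq$ by $Z$, and put $I_1=\frac1{2\pi}\int_0^{2\pi}\alpha(\partial_\psi)\,d\psi$. At $(\cE_*,\hat J_*)$, Hamilton's equations give $d\alpha(\partial_\cE,\partial_\psi)=1/\nu$, whence $\partial_\cE I_1=1/\nu$. We may therefore replace $(\cE,\hat J)$ by $I=(I_1,\hat J)$, and $\cE=\sh(I)$ is tame.

In the variables $(I,\psi)$, the function $\Sigma=\int_0^\psi(\alpha(\partial_\psi)-I_1)\,d\psi$ is tame and periodic in $\psi$. Hence
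$$\alpha=I_1\,d\psi+d\Sigma-\beta\cdot dI$$
for a tame vector $\beta(I,\psi)$, periodic in $\psi$. With $\varphi:=(\psi,\hat\xi)+\beta$, the symplectic form $d\alpha+d\hat J\wedge d\hat\xi$ becomes $dI\wedge d\varphi$.

At $I=I_*$ we have $\partial_\psi\varphi_1=d\alpha(\partial_{I_1},\partial_\psi)=1$. So, for $|I-I_*|<R^{-C}$, the map $\psi\mapsto\varphi_1$ is a diffeomorphism of the circle with a tame inverse. This defines $\Psi$. In one period $\beta$ returns to its initial value, so $\varphi_1$ advances by $2\pi$ and $\hat\varphi$ by \eqref{adv}.
\end{proof}

Let $\Omega(I):=\hat\omega/\omega_1$. Vary $\hat I$, and adjust $I_1$ so that $E=\sh(I)-\frac12|A\hat I|^2$ stays equal to $E_*$. The adjustment is tame, because $1/\omega_1$ is tame. By \eqref{adv} and Lemma~\ref{drift}, the resulting derivative of $\Omega$ with respect to $\hat I$ has a tame inverse. Thus {\sl the differential $\Omega'(I_*)$ has a tame right inverse}.

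Put $S=\sh''(I_*)$. For a fixed $u=(u_1,\hat u)\in\C^n$, differentiate the identity $\omega\cdot u=\omega_1(u_1+\Omega\cdot\hat u)$ at $I_*$, where all quantities are evaluated from now on:
$$Su=\frac{\omega\cdot u}{\omega_1}\,\nabla\omega_1+\omega_1\,\Omega'^{\,T}\hat u .$$
This bounds $\hat u$, and the identity itself then bounds $u_1$. We obtain
\begin{equation}\label{bruno}
|u|\le R^C\big(|Su|+|\omega\cdot u|\big).
\end{equation}

Let $S_\lambda:=S+\lambda\,\omega\omega^T$. Since $S$ is real and symmetric, for $|u|=1$ we have
$$|\omega\cdot u|^2={\rm Im}\,(\bar u\cdot S_\ii u)\le|S_\ii u|,\qquad |Su|\le|S_\ii u|+|\omega|\,|\omega\cdot u| .$$
By \eqref{bruno}, $|S_\ii u|\ge R^{-C}$ for every unit vector $u$, and so $|\det S_\ii|\ge R^{-C}$. The function $\lambda\mapsto\det S_\lambda$ is affine, because $\omega\omega^T$ has rank one. Hence
$$|\det S_0|\ge R^{-C}\qquad\text{or}\qquad|\det S_1|\ge R^{-C}.$$

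In the variables $(I,\varphi)$ the full Hamiltonian is $\mathsf H=\sh+\tilde P$, where $\tilde P=P\circ\Psi$ is negligible on a complex $R^{-C}$--neighbourhood of $\{I_*\}\times\T^n$. In the first case, apply (KAM) to $\mathsf H$. In the second case, shrink the neighbourhood so that $|\sh-\cE_*|\le1$ on it, and apply (KAM) to
$$e^{\mathsf H-\cE_*}=e^{\sh-\cE_*}+e^{\sh-\cE_*}(e^{\tilde P}-1).$$
The first summand has Hessian $S_1$ at $I_*$, and the second is negligible. Each KAM torus of this Hamiltonian lies in a level set of $\mathsf H$, on which the two Hamiltonian vector fields differ by a constant positive factor. It is therefore a KAM torus of $\mathsf H$. In both cases $H\circ\Phi$ has property $(*)$ at $w_*$.

We have proved that $H$ has property $(*)$ at every good point, with uniform constants. A maximal $R^{-C}$--separated set of good points has a tame number of elements, and the corresponding balls cover all good points. So the good points that lie on no KAM torus form a set of negligible outer measure. Together with Lemma~\ref{meas}, this gives \eqref{goal} and proves part {\bf (a)}.\qed

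\bigskip\noindent
We turn to {\bf part (b)}. For $k\in\Z^n_*$, consider the condition
\begin{itemize}
\item[(Q$_k$)] $F_k''\,\big(3F_k''F_k''''-5(F_k''')^2\big)\ne0$ at every real critical point of $F_k$.
\end{itemize}
It is open in the $C^4$ topology, and it implies (P2) and (P3) for this $k$.

{\sl When the coefficients $f_{jk}$, $j\ge2$, are fixed, {\rm(Q$_k$)} holds for almost every $f_k\in\C$.} Indeed, write $F_k=2\,{\rm Re}(f_ke^{\ii q})+g(q)$. The point $q$ is critical exactly when $2f_ke^{\ii q}=u+\ii g'(q)$ for some real $u$. At such a point
$$F_k''=g''-u,\qquad F_k'''=g'+g''',\qquad F_k''''=g''''+u .$$
The expression in (Q$_k$) is then a cubic polynomial in $u$ with leading coefficient $3$. By Fubini's theorem it vanishes on a null set of pairs $(q,u)$. The exceptional values of $f_k$ form the image of this set under the smooth map $(q,u)\mapsto\frac12e^{-\ii q}(u+\ii g'(q))$, which is again a null set.

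Now let the $z_k$, $k\in\Z^n_\sharp$, be independent and uniformly distributed in discs with arbitrary bounded centres and with radii between $1/|k|_1$ and $1$. Almost surely (Q$_k$) holds for all $k$. The probability that $|z_k|<\delta|k|_1^{-(n+3)/2}$ for some $k$ is at most $\delta^2\sum_k|k|_1^{-n-1}\le C\delta^2$. Letting $\delta\to0$, we see that $f$ almost surely lies in the Borel set
$$\Big\{f:\ \inf_{k\in\Z^n_*}|k|_1^{(n+3)/2}|z_k|>0,\ \text{ (Q$_k$) holds for all }k\in\Z^n_*\Big\},$$
whose elements satisfy (P1)--(P3). Centres $0$ and radii $1$ give $\mu_s(\cP_s)=1$. Radii $1/|k|_1$ and arbitrary centres give all the translates of one compactly supported measure, and this proves prevalence.

Finally, for $0<\delta<\frac14$, the set
$$\mathcal O_\delta=\Big\{f:\ \inf_{k\in\Z^n_*}|z_k|>\delta,\ \text{ (Q$_k$) holds for }|k|_1\le K_s(\delta)\Big\}$$
is open, and its intersection with the unit ball lies in $\cP_s$. Given $f$ in the ball, move each $z_k$ with $k\in\Z^n_*$ by less than $3\delta$, so that $2\delta<|z_k|<1$ and (Q$_k$) holds. This is possible because the exceptional null sets depend only on coefficients that are not moved. The new function lies in $\mathcal O_\delta$ and in the ball. Hence $\bigcup_\delta\mathcal O_\delta$ meets the unit ball in a relatively open and dense subset contained in $\cP_s$.\qed

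\small
\begin{thebibliography}{99}

\bibitem{AKN} V.I. Arnold, V.V. Kozlov, A.I. Neishtadt, {\sl Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006.

\bibitem{BBCZ} S. Barbieri, L. Biasco, L. Chierchia, D. Zaccaria, Singular KAM theory for convex Hamiltonian systems, {\sl Regul. Chaotic Dyn.} 30 (2025), 538--549.

\bibitem{BC15} L. Biasco, L. Chierchia, On the measure of Lagrangian invariant tori in nearly--integrable mechanical systems, {\sl Rend. Lincei Mat. Appl.} 26 (2015), 423--432. We refer to the version arXiv:1503.08145.

\bibitem{BC18} L. Biasco, L. Chierchia, Explicit estimates on the measure of primary KAM tori, {\sl Ann. Mat. Pura Appl.} 197 (2018); arXiv:1612.01903.

\bibitem{BC20} L. Biasco, L. Chierchia, On the topology of nearly--integrable Hamiltonians at simple resonances, {\sl Nonlinearity} 33 (2020); arXiv:1907.09434.

\bibitem{BC23} L. Biasco, L. Chierchia, Complex Arnol'd--Liouville maps, {\sl Regul. Chaotic Dyn.} 28 (2023).

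\bibitem{BC24} L. Biasco, L. Chierchia, Global properties of generic real--analytic nearly--integrable Hamiltonian systems, {\sl J. Differential Equations} 385 (2024).

\bibitem{BC} L. Biasco, L. Chierchia, Measure of primary and secondary KAM tori in mechanical systems, {\sl Ann. of Math.} We refer to the preprint version, Singular KAM theory, arXiv:2309.17041.

\bibitem{K} A.N. Kolmogorov, On the conservation of conditionally periodic motions under small perturbation of the Hamiltonian, {\sl Dokl. Akad. Nauk SSSR} 98 (1954), 527--530.

\bibitem{MNT} A.G. Medvedev, A.I. Neishtadt, D.V. Treschev, Lagrangian tori near resonances of near--integrable Hamiltonian systems, {\sl Nonlinearity} 28 (2015); arXiv:1311.0132.

\bibitem{Nei} A.I. Neishtadt, Estimates in the Kolmogorov theorem on conservation of conditionally periodic motions, {\sl J. Appl. Math. Mech.} 45 (1981), 766--772.

\bibitem{P82} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, {\sl Comm. Pure Appl. Math.} 35 (1982), 653--696.

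\bibitem{P93} J. P\"oschel, Nekhoroshev estimates for quasi--convex Hamiltonian systems, {\sl Math. Z.} 213 (1993), 187--216.

\bibitem{P01} J. P\"oschel, A lecture on the classical KAM theorem, {\sl Proc. Sympos. Pure Math.} 69 (2001), 707--732.

\bibitem{Roy} N. Roy, The geometry of nondegeneracy conditions in completely integrable systems (corrected version), {\sl Ann. Fac. Sci. Toulouse Math.} 15 (2006), 383--397.

\end{thebibliography}
\end{document}
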